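\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\mathcal U}
\newcommand{\T}{\mathcal C}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathbf K}
\newcommand{\f}{\mathfrak f}
\newcommand{\z}{\mathfrak z}
\newcommand{\n}{\mathfrak n}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\SO}{\mathrm{SO}}

\begin{document}

\title{Cochains, discrete instantons, and doubling metrics on four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
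We show that Freedman's $E_8$-manifold carries no metric which is doubling and linearly locally contractible. In every other dimension, all closed manifolds carry such metrics. No assumption is made on Hausdorff measure, so currents and upper gradients are not available. We work instead with cochains on nets whose mesh varies from point to point, and we construct a finite-dimensional version of the anti-self-duality equation in which the mesh is determined by the solution.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
A metric space is \emph{doubling} if every ball can be covered by a fixed number of balls of half the radius. It is \emph{linearly locally contractible} if, for some $\Lambda\geq1$, every ball of radius $r<\operatorname{diam}/\Lambda$ is contractible in the concentric ball of radius $\Lambda r$. Together these conditions bound the geometry and the topology of the space at all places and scales. They underlie much of analysis on metric manifolds. When an $n$-manifold is moreover Ahlfors $n$-regular, it supports a Poincar\'e inequality \cite{Sem1}, see also \cite{BMW}, and the upper gradient calculus of \cite{HK} applies. Rajala and Wenger \cite{RW} extended that calculus to higher degrees, with cochains taking the place of differential forms in spaces without charts.

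A basic question is whether these conditions restrict the underlying manifold. If $n\neq4$ they do not, since every closed topological $n$-manifold has a Lipschitz structure \cite{Sul}. For $n=4$, Donaldson and Sullivan \cite{DS} carried Yang--Mills theory over to Sobolev forms and proved that some manifolds have no quasiconformal atlas. However, a metric can have all the properties above without admitting quasiconformal charts \cite{Sem2}. Whether every closed four-manifold has such a good metric is among the questions raised by Heinonen and Semmes \cite{HS}.

We show that the answer is negative, and that the obstruction has nothing to do with measure. It is present already for doubling metrics, which need not admit any rectifiable curve or any non-zero current.

\subsection{Main results}

\begin{theorem}\label{main}
Let $X$ be a closed, simply connected, oriented topological four-manifold with negative definite intersection form. If $X$ admits a doubling, linearly locally contractible metric, then every class in $H^2(X;\Z)$ of square $-2$ is a sum of two classes of square $-1$.
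\end{theorem}

Freedman \cite{Fre} constructed a closed simply connected manifold with intersection form $-E_8$. This form has vectors of square $-2$ and none of square $-1$.

\begin{corollary}
The $E_8$-manifold admits no doubling, linearly locally contractible metric. In particular, it has no Ahlfors $Q$-regular linearly locally contractible metric for any $Q$, and it is not homeomorphic to a linearly locally contractible subset of any Euclidean space.
\end{corollary}

The same holds for $E_8\#E_8$, whose Kirby--Siebenmann invariant vanishes. In rank at most $22$, Theorem~\ref{main} gives the full conclusion of Donaldson's theorem \cite{Don}, because in this range every non-zero unimodular definite lattice has a vector of norm $1$ or $2$ \cite{CS}. We do not prove diagonalizability in higher rank. It is essential that $X$ is a manifold: the $E_8$-plumbing with a cone attached to its boundary is a polyhedral homology manifold with the same form.

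\subsection{A discrete instanton equation}
Our contradiction is that of Fintushel and Stern \cite{FS}: a compact one-dimensional moduli space with an odd number of boundary points. The task is to produce such a space when there are no differential forms.

At each scale, $X$ is modeled by a cochain complex with bounded coefficients which satisfies Poincar\'e duality locally. A connection assigns rotations to the edges of all these complexes, and its curvature is a $2$-cochain. The Hodge star is replaced by the sign of an operator built from the coboundary and the cup product. The resulting equation bounds the $\ell^2$-norm of the curvature at the scale where it is posed, and at no other scale. This is why no fixed mesh suffices. We therefore let the connection choose the mesh, which is refined only where curvature is large. Refinement costs energy, so only boundedly many cells of each fine scale are in use.

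It remains to prevent the mesh from becoming arbitrarily fine. Annuli in $X$ need not be simply connected in any uniform sense, so small curvature on an annulus does not make the connection almost trivial there. We deal with this by modifying the equation on certain annuli. The modification contracts the curvature by an arbitrarily large factor and creates essentially no energy.

\subsection{Relation to earlier work}
Besides \cite{FS,DS}, the closest results are those of Taubes \cite{Tau} and Kato \cite{Kat}, who obstruct smooth ends that are periodic or of bounded type. The idea that a finite set of Chern--Simons values forces flat connections on a long neck comes from Daemi \cite{Dae}, and the use of \L ojasiewicz inequalities on necks from \cite{MMR}. Topological charges of lattice connections go back to \cite{Lus,PS}. The operator $d+d^*+S$ is taken from Higson and Roe \cite{HR1}, and our moving mesh resembles the domain walls of \cite{Kap}. The index computation is a torus trick with almost flat bundles in the style of \cite{Gro}; the coefficient it determines is an analog of Quinn's local index \cite{Qui}.

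\subsection{Organization of the paper}
Section~\ref{prelim} contains algebraic preliminaries and a lemma on analytic functions. In Section~\ref{cochains} we construct the cochain complexes and prove an index formula. Connections, their charge, and their mesh are introduced in Section~\ref{connections}. In Section~\ref{necks} we define the equation and prove the a priori estimates. The proof of Theorem~\ref{main} is completed in Section~\ref{proof}.

\section{Preliminaries}\label{prelim}

\subsection{Notation}
From now on $X$ is as in Theorem~\ref{main}, with a doubling, linearly locally contractible metric $\dist$. The letter $d$ is reserved for coboundary operators. We write $a\lesssim b$ or $a=O(b)$ if $|a|\leq Cb$ with $C$ independent of position and scale. Cochains carry the $\ell^2$-norm $|\cdot|$. For $x\in\R$ we put $[x]=\min\{1,\max\{0,x\}\}$.

\subsection{Poincar\'e complexes}

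\begin{defn}
An \emph{$\eta$-Poincar\'e complex with bound $L$} is a finite-dimensional Hilbert space $C=C^0\oplus\dots\oplus C^5$ with operators $d$ of degree $1$, $H$ of degree $-1$, and $S,S'\colon C^k\to C^{4-k}$, all of norm at most $L$, such that $S=S^*$ and
\begin{equation}\label{poinc}
d^2=0,\quad Sd+d^*S=0,\quad dS'+S'd^*=0,\quad (1-S'S-dH-Hd)|_{C^{\leq4}}=0
\end{equation}
up to operators of norm at most $\eta$. If $\eta=0$ we call $C$ a \emph{Poincar\'e complex}.
\end{defn}

Let $B$ be the self-adjoint operator on $C^{\leq4}$ obtained by compressing $d+d^*+S$ and subtracting $Md^*d$ on $C^4$. Here $M$ is a large constant.

\begin{lemma}\label{gap}
If $M$ is large in terms of $L$, there are $\eta,c>0$ such that $|Bv|\geq c|v|$ in every $\eta$-Poincar\'e complex with bound $L$.
\end{lemma}

\begin{proof}
Let first $\eta=0$. By \eqref{poinc}, $d=dHd$ on $C^4$, so $d^*d\geq L^{-2}$ on the orthogonal complement of the $4$-cocycles. Replace $C^4$ by the cocycles and drop $C^5$. The compression of $S$ is then a chain map to the dual complex with a left homotopy inverse. Being self-adjoint, it is a homotopy equivalence. Hence its cone, with differential $\delta=\left(\begin{smallmatrix}d&0\\S&d^*\end{smallmatrix}\right)$, has a bounded contraction, and $\delta+\delta^*$ has a bounded inverse. This operator is unitarily equivalent to $(d+d^*+S)\oplus(d+d^*-S)$, compare \cite{HR1}. The discarded part of $C^4$ changes the Schur complement only by $O(1/M)$. The argument is valid in Hilbert spaces of any dimension, so the case of small $\eta$ follows by contradiction, passing to an ultraproduct.
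\end{proof}

Let $P_+$ be the positive spectral projection of $B$, and define
$$\ind C=\dim C^1+\dim C^3-\operatorname{rank}P_+ .$$
The index is additive, independent of $M$, and constant in continuous families. If $S=0$, the form $B$ vanishes on the odd part and is non-positive on the even part, so $\ind C=0$. If $\eta=0$, we may replace $S$ by a small multiple and use the Hodge decomposition to get $\ind C=b_1-b_0-b^+$.

Suppose next that $C_{j_0},\dots,C_D$ are Poincar\'e complexes and that $R\colon C_{j+1}\to C_j$ are chain equivalences with $R^*S_jR$ homotopic to $S_{j+1}$. (Our complexes will be truncations of longer ones, on which these equivalences and homotopies are defined at least up to degree $6$.) For $t\in[j_0,D]$ and $x=4(t-j)$ put
$$\beta_j=[x],\qquad \varphi_j=[x-1],\qquad \alpha_j=1-[x-2],\qquad\lambda_j=1-[x-3].$$
The \emph{telescope at height $t$} is the space $\T^k=\bigoplus_jC_j^k\oplus\bigoplus_{j<D}C_j^{k-1}$, with elements $(c_j,b_j)$ and operators
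\begin{equation}\label{tel}
d(c_j,b_j)=(\lambda_jdc_j,\ \alpha_jRc_{j+1}-\beta_jc_j-\lambda_jdb_j),\qquad S(c_j,b_j)=((\varphi_{j-1}-\varphi_j)S_jc_j,\,0).
\end{equation}

\begin{lemma}\label{telescope}
The telescope is a Poincar\'e complex, with a bound depending only on the norms of the given maps and homotopies. At $t=j$ it is the direct sum of $C_j$ and of complexes with $S=0$.
\end{lemma}

\begin{proof}
For $t\in[j,j+1]$ the telescope splits into blocks. The blocks $(c_i,b_i)$ with $i<j$ are cones of identity maps, and the blocks $(b_i,c_{i+1})$ with $i>j$ are cones of $R$. All of these are contractible. There remains the block $(c_j,b_j,c_{j+1})$. While $\alpha_j=1$, its projection to $C_j$ has the cone of $R$ as kernel. Once $\beta_j=1$, its projection to $C_{j+1}$ has the cone of an identity as kernel. So the projections on which $S$ is built are equivalences. While $\varphi_j$ varies, both are used, and they pull $S_j$ and $S_{j+1}$ back to homotopic operators.
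\end{proof}

\subsection{Radial vector fields}

\begin{lemma}\label{radial}
Let $\Phi$ be an analytic map from a compact analytic manifold to $\R^n$. Let $\f$ be analytic near $\{\Phi=0\}$ and vanish on this set, with $|\nabla\f|\lesssim|\Phi|$. Given $K$ and $K_1$, there are $\gamma,t_0>0$ and a smooth vector field $V(y,t)$, defined for $0<t<t_0$ and $|\Phi(y)|\leq K_1t$, such that
$$|V|\leq t^\gamma,\qquad|V\Phi+\Phi|\leq t^{1+\gamma},\qquad|V\f+\mu\f|\leq t^{2+\gamma}.$$
Here $\mu=\mu(y,t)\in[1,2]$, and $\mu=2$ if $|\f|\leq Kt^2$. If the data are equivariant under a compact group, so is $V$.
\end{lemma}

\begin{proof}
Let $\Delta(y,t)$ be the infimum of $|V|+|V\Phi+\Phi|/t+|V\f+\mu\f|/t^2$ over all tangent vectors $V$ and all allowed $\mu$. This function is globally subanalytic. We claim that $\Delta\to0$ uniformly as $t\to0$. Otherwise curve selection \cite{vdDM} gives an analytic arc $y(\tau)$, with $t=\tau^k$, on which $\Delta$ is bounded below. Take $V=-\tau y'/k$. Since $\Phi=O(\tau^k)$, we get $V\Phi+\Phi=O(\tau^{k+1})$. Moreover, $\f$ vanishes to some order $l>k$. If $l\geq2k$ then $V\f+2\f=O(\tau^{2k+1})$. If $l<2k$ then $|\f|>Kt^2$ for small $\tau$, and $-V\f/\f\to l/k\in(1,2)$. In both cases $\Delta\to0$, which proves the claim.

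By the \L ojasiewicz inequality, $\Delta<t^\gamma$ for some $\gamma>0$ and small $t$. The conditions on $V$ are convex, and a vector that satisfies them strictly at a point also does so nearby. A partition of unity and averaging finish the proof.
\end{proof}

\section{Cochains on metric manifolds}\label{cochains}

\subsection{Local models}
A \emph{scale} on a closed oriented four-manifold $Y$ is a sequence of finite open covers $\U_0,\dots,\U_m$ with three properties. Each cover has multiplicity at most $\nu$, where $\nu\geq8$. The star of each member of $\U_i$ is contractible inside a member of $\U_{i+1}$. Each member of $\U_m$ meets at most $N$ members of all the covers.

We call a set \emph{small} if it lies in a member of some $\U_i$. Each step below raises $i$ by an amount depending only on $\nu$, and we take $m=m(\nu)$ larger than the total. Our complexes have bases of \emph{cells}, and every cell has a base vertex, which is a point of $Y$. An operator is \emph{local} if its matrix entries are bounded in terms of $\nu$ and $N$, and vanish unless the two cells lie in a common small set.

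Let $\K$ be the simplicial complex of small sets of vertices. For simplicial cochains $u,v$, let $u\cdot v$ be the cochain obtained by integrating the wedge product of their Whitney forms. This product is graded commutative and obeys the Leibniz rule.

\begin{proposition}\label{model}
For every scale there is a chain complex $C_*$ of free abelian groups, with local boundary operator and boundedly many cells in each small set, which has the following properties in degrees at most $\nu+1$.
\begin{enumerate}
\item[(i)] There is one vertex in each member of $\U_0$, and vertices whose sets meet are joined by an edge. The $2$-cells are attached along edge paths. A closed edge path of bounded length in a small set bounds a disc made of boundedly many $2$-cells in a small set.
\item[(ii)] A reduced cycle with small support bounds a chain with small support.
\item[(iii)] A $k$-cocycle with small support is the coboundary of a cochain with small support, provided that $k\neq4$ or that it vanishes on $[Y]$.
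\item[(iv)] There are a cycle $z$ with bounded coefficients representing $[Y]$, and local chain maps $\iota\colon C_*\to\K$ and $\pi\colon\K\to C_*$ fixing the vertices, such that
$$\langle Sc,c'\rangle=\pm\langle\pi^*c\cdot\pi^*c',\iota z\rangle$$
makes the real cochain complex a Poincar\'e complex with local $S,S',H$. The sign is $+$ if $c$ has degree $2$ or $3$, and $-$ otherwise.
\end{enumerate}
\end{proposition}

\begin{proof}
We use the method of acyclic carriers. Between complexes with boundedly many cells in each small set it produces local operators. Indeed, each step solves an integer linear system of bounded size with bounded coefficients, and there are only finitely many such systems.

Take as $2$-cells all simple closed edge paths in members of $\U_i$, for a suitable $i$. A closed edge path in a small set is shadowed by a loop, which contracts in a small set. Approximating the contraction by edge paths gives (i).

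Let $\Sigma$ be the complex of singular simplices contained in members of $\U_0$. Suppose that $C$ is built up to degree $k\geq2$ and that (ii) holds below degree $k$. Then there are chain maps $f\colon C\to\Sigma$ and $g\colon\Sigma_{\leq k}\to C$ and, below degree $k$, a homotopy $K$ between $gf$ and the identity, all with small carriers. The cycles $\sigma-gf\sigma-K\partial\sigma$, for $k$-cells $\sigma$, and $g\partial\sigma'$, for $(k+1)$-simplices $\sigma'$ of $\Sigma$, lie in members of one cover $\U_i$. For each member of $\U_i$, add $(k+1)$-cells whose boundaries form a bounded basis of the $k$-cycles in it. A $k$-cycle $x$ with small support is now homologous to $gfx$, and $fx$ bounds in a small set. This gives (ii). It also shows that $f$ and $g$ are inverse equivalences with small carriers.

If an inclusion $U\subset U'$ of open sets is null-homotopic, then by Poincar\'e duality $H^k_c(U)\to H^k_c(U')$ vanishes for $k\neq4$, and for $k=4$ it kills the classes that vanish on $[Y]$. This gives (iii). In particular, on the $4$-cocycles supported in a sufficiently large small set, evaluation on $[Y]$ is a homomorphism onto $\Z$ whose kernel is determined by the local combinatorics. It is therefore uniformly bounded, and it takes the value $1$ on a bounded cocycle.

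We now find $z$. A cycle with small support in the nerve of $\U_i$ can be realized by a singular cycle, so it bounds in the nerve of a later cover. By induction on the degree we get a local chain map from $C_*$ to one of these nerves, and by (ii) a local chain map back. The composition is locally homotopic to the identity and vanishes in degrees at least $\nu$. Thus there is a local $H_0$ with $dH_0+H_0d=1$ on $C^\nu$. Using (iii) and descending induction we extend this identity to all degrees from $5$ to $\nu$. For a $4$-cochain $c$, the cochain $c-H_0dc$ is a cocycle. Set $z(c)=\langle c-H_0dc,[Y]\rangle$.

The maps $\iota$ and $\pi$ exist by acyclic carriers. The first two identities in \eqref{poinc} follow from the properties of the product. By (iii) there is a local chain map from $C_*$ to $C^{4-*}$ sending each vertex to a cocycle with value $1$ on $[Y]$. Its composition with $S$ preserves the augmentation, up to our choice of signs, so by (ii) it is locally homotopic to the identity. Transposing gives $S'$ and $H$.
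\end{proof}

Choose nested maximal $2^{-j}$-separated sets $V_j\subset X$. For a large constant $\Lambda_1$, the balls of radius $2\Lambda_1^i2^{-j}$ around maximal $\Lambda_1^i2^{-j}$-separated sets form a scale on $X$. The constants $\nu$ and $N$ do not depend on $j$, for $j$ at least some $j_0$. Let $C_j$ be the resulting cochain complex, with vertex set $V_j$ and with edges joining the vertices at distance at most $4\cdot2^{-j}$. Its cells are said to have \emph{level} $j$.

By acyclic carriers there are local equivalences $R\colon C_{j+1}\to C_j$, which restrict functions to $V_j$ and evaluate $1$-cochains on chosen edge paths. From now on $\K$ has the vertices of all levels, and its simplices are the sets of nearby vertices whose levels differ by at most one. We write $z_j$ for the fundamental cycle of level $j$ in $\K$. Two bounded cycles that agree on cocycles with small support differ by the boundary of a bounded chain, namely their difference composed with $H_0$. Hence
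$$z_{j+1}-z_j=\partial\Gamma_j$$
for a bounded chain $\Gamma_j$ in $\K$. Evaluating products on $\Gamma_j$ gives a local homotopy between $R^*S_jR$ and $S_{j+1}$. So Lemma~\ref{telescope} applies, with a bound independent of $D$.

\subsection{The index}
Suppose that a unitary parallel transport is given along the edges. We \emph{twist} a local operator by multiplying each matrix entry by the transport along a short edge path between the base vertices. If all $2-$cells have holonomy within $\eps$ of the identity, then by (i) twisting respects products up to $O(\eps)$. The twisted complex is then an $O(\eps)$-Poincar\'e complex.

Let $V$ be a Hermitian vector bundle on $X$. Choose isometries between nearby fibers, depending continuously on the two points and equal to the identity on the diagonal. They twist $C_j$ for all large $j$. By Lemma~\ref{telescope}, the index is the same at all levels from which on the holonomies are small. It therefore depends only on $V$, and we denote it by $\ind V$.

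\begin{theorem}\label{index}
We have $\ind V=-\operatorname{rank}V-2\langle\ch_2V,[X]\rangle$.
\end{theorem}

We use the following known fact. Let $Y$ be a triangulated flat four-torus, and let $W_k$ be Hermitian bundles with connections whose curvatures tend to zero uniformly. Then, for large $k$, the operator $d+d^*+S$ on the twisted simplicial cochains has signature $4\langle\ch_2W_k,[Y]\rangle$. Indeed, the $W_k$ assemble into a flat bundle of modules over a $C^*$-algebra \cite{HaS}, the simplicial signature with such coefficients is the index of the signature operator \cite{HR2}, and the Atiyah--Singer formula applies. See also \cite{Gro}.

\begin{proof}
The index is additive and invariant under complex conjugation, and it equals $-1$ for the trivial line bundle. Hence $\ind V=-\operatorname{rank}V+I\langle\ch_2V,[X]\rangle$ for some constant $I$. We must show that $I=-2$.

\emph{Step 1: excision.} Suppose that two twistings agree outside a set $Q_0$, and let $B_1,B_2$ be their operators. Let $\mu$ and $\psi$ be slowly varying functions with values in $[0,1]$, such that $\mu=0$ near $Q_0$ and $\psi=1$ near $\{\mu<1\}$. The square of
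$$\begin{pmatrix}\psi B_2\psi&\mu\\ \mu&-\psi B_1\psi\end{pmatrix}$$
is diagonal up to a small error, and by Lemma~\ref{gap} it is bounded below. Deforming $\psi$ to $1$ and then $\mu$ to $0$, we see that the signature of this operator is twice the difference of the two indices. So the difference depends only on the data near the support of $\psi$. It does not change if the same summand is added to both bundles there.

\emph{Step 2: a scale on a torus.} Embed $T^3\times(-3,3)$ in a chart of $X$, and regard it also as a subset of $T^3\times(\R/6\Z)$. Put $Q=T^3\times[-1,1]$. Let $Y$ be a large finite cover of this four-torus in the directions of $T^3$. For large $n$ and small $\theta_0$ put $r(x)=\max\{2^{-n},\theta_0\dist(x,Q)\}$.

Let $\U_i$ consist of two kinds of sets. The first are the lifts of the balls of radius $2\Lambda_1^ir$ around a maximal $\Lambda_1^ir$-separated subset of $T^3\times[-\frac52,\frac52]$. The second are Euclidean boxes, namely products of cubes of side $\Lambda_1^i$ from a cover of bounded multiplicity with the interval $(a_i,6-a_i)$, where $2>a_0>\dots>a_m>\frac32$. If $\theta_0$ is small, all the balls have tiny Euclidean diameter. A star that involves a box then lies in a box of the next cover, and any other star contracts in a ball of the next cover. So we have a scale on $Y$. Its multiplicity $\nu$ is independent of all choices. The constant $N$ is independent of $n$, since $r$ is bounded below on the boxes. All choices in Proposition~\ref{model} are local, so over $T^3\times[-0.9,0.9]$ we may take the complex on $Y$ to be the lift of $C_n$.

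\emph{Step 3: almost flat bundles.} Write $Y=T^2\times T^2$, with the interval direction in the second factor. On each factor take a line bundle of degree one on a $k$-fold cover, with curvature $O(1/k)$, and push it forward. On the second factor, cover in the circle direction, and let the line bundle be trivial with its connection outside $|x_4|<\frac12$. Let $W_1$ be the tensor product of the two bundles. Define $W_2$ in the same way, with the trivial line bundle on the second cover. Then $W_1$ and $W_2$ have curvature $O(1/k)$ and agree outside $|x_4|<\frac12$, and their second Chern characters are $1$ and $0$.

For fixed $n$, our complex on $Y$ is equivalent over $\R[\pi_1Y]$ to that of a triangulation, compatibly with $S$. By Lemma~\ref{telescope} and the quoted fact, the indices of $W_1$ and $W_2$ differ by $-2$ when $k$ is large. If $n$ is large in terms of $N$, Step 1 applies with $\psi$ supported over $T^3\times[-0.9,0.9]$. The operator of Step 1 is unchanged if we push the two bundles forward to $T^3\times(-3,3)\subset X$.

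On a fixed finite cover by open sets, the push-forward of $W_2$ has frames in which its connection forms are $O(1/k)$ and its transition functions are constant up to $O(1/k)$. A partition of unity thus represents it by a field of projections which is equicontinuous in $k$. Add the complementary bundle, with the transport given by projecting. The sum is a trivial bundle, whose transport over short distances is close to the identity, uniformly in $k$. We extend it to $X$ by interpolating to the identity outside $Q$. Replacing $W_2$ by $W_1$ inside $Q$ gives a second bundle on $X$. If $n$ is large, independently of $k$, both have small holonomies at all levels from $n$ on. Their second Chern characters differ by $1$, and by Step 1 their indices differ by $-2$. Hence $I=-2$.
\end{proof}

\section{Connections and their mesh}\label{connections}

\subsection{Connections}
Fix a finest level $D$; it will be chosen last. A \emph{connection} $y=(y_j)$ assigns to each oriented edge of level $j\in[j_0,D]$ an element of $\SO(3)$, and its inverse to the reversed edge. The gauge group is $\SO(3)^{V_D}$. For $v\in V_{j+1}$ let $v^*$ be a nearest point of $V_j$. Then $v^*$ is equal or adjacent to $v$ at level $j+1$. If $v,v'$ are adjacent at level $j+1$, then $v^*,v'^*$ are equal or adjacent at level $j$. We use three cochains with values in $\mathfrak{so}(3)$, defined wherever the logarithms are:
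\begin{itemize}
\item the \emph{curvature} $F_j$, the logarithm of the holonomy around the $2$-cells of level $j$;
\item the \emph{mismatch} $m_j(e)=\log\big(y_j(e)^{-1}y_{j+1}(Re)\big)$, where $Re$ is the path representing $e$;
\item the \emph{detail} $a_{j+1}(e)=\log\big(\tilde y(e)^{-1}y_{j+1}(e)\big)$, where $\tilde y(vv')=y_{j+1}(vv^*)\,y_j(v^*v'^*)\,y_{j+1}(v'^*v')$.
\end{itemize}
The detail vanishes on the edges $vv^*$. For fixed $k$, we may use as coordinates the connection $y_k$, the values on the edges $vv^*$ and the details at levels above $k$, and the mismatches at levels below $k$. If we change $y_k$ by at most $\delta$ and $a_j$ by at most $\delta_j$, then each edge of level at least $k$ changes by at most $\delta+\sum\delta_j$.

Let $\theta,\eps>0$ be small. A \emph{height function} is a function $h\colon X\to[j_0,D]$ such that $2^{-h}$ is $\theta$-Lipschitz. The height of a cell or simplex is the value of $h$ at a base vertex. On neighboring cells of level at least $h-20$, the height varies by $O(\theta)$. We call $y$ \emph{admissible} for $h$ if all mismatches are at most $10\eps$, and if $|F_j|\leq10\eps$ on all cells of level $j\geq h$. The curvature is then $O(\eps)$ at all levels $j\geq h-20$.

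By Proposition~\ref{model}(i), near such a cell there is a gauge in which $y=\exp b$ on any bounded range of these levels. Here $|b|$ is bounded by the nearby values of $|F|$ and $|m|$, and
\begin{equation}\label{gauge}
F_j=db_j+O(|b|^2),\qquad m_j=Rb_{j+1}-b_j+O(|b|^2).
\end{equation}

We define the \emph{size} $\rho=\rho(y)\geq0$ on the edges and $2$-cells of level $j$ by
$$\rho^2=[h-j+1]\,|m_j|^2+[j-h+1]\,4^{j-h}|a_j|^2\quad\text{and}\quad\rho^2=\big[2-|j-h|\big]\,|F_j|^2,$$
respectively. On any cell $\sigma$ of level at least $h-20$, however fine,
\begin{equation}\label{control}
|F|^2+|m|^2+|a|^2\lesssim\sum\{\rho^2(\sigma'):\dist(\sigma,\sigma')\lesssim2^{-h}\}.
\end{equation}
Indeed, a loop of level $j>h$ projects by the maps $v\mapsto v^*$ to a loop of no greater length at a level near $h$, and the details met on the way are summable.

\subsection{The charge}
Normalize the inner product on $\mathfrak{so}(3)$ so that the Chern--Weil form $\langle F\wedge F\rangle$ represents $p_1/4$. Consider a simplex of $\K$ with level at least $h-20$ and barycentric coordinates $x_v$. Let $y_{vv'}$ be the transports along short paths between its vertices. The matrix $(x_vx_{v'}y_{vv'})/\sum x_v^2$ is close to a projection of rank $3$. The range of its spectral projection is a bundle with a connection, compatible with passing to faces. Integrating $\langle F\wedge F\rangle$ over $4$-simplices gives a cocycle $p(y)$, which is analytic in $y$. In the gauge \eqref{gauge}, the connection is to first order the Whitney form of $\pi^*b$, after a reparametrization of the simplex. Hence, on simplices of level $j$,
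\begin{equation}\label{quad}
p(y)=\pi^*F_j\cdot\pi^*F_j+O(|b|^3).
\end{equation}
Pulling back by a partition of unity of level $D$ gives an $\SO(3)$-bundle $E_y$ on $X$.

Evaluate $\varphi_j$ at $t=h$, and put
$$z_h=z_{j_0}+\partial\sum_j\varphi_j\Gamma_j=\sum_j(\varphi_{j-1}-\varphi_j)z_j+O(\theta).$$
This cycle lives on levels within $2$ of $h$, and it is homologous to $z_D$ through levels at least $h-2$. The \emph{charge density} is the function $q(y)=-z_h\,p(y)$ on $4$-simplices. For a function $\zeta$ on $X$ we write $\E(\zeta,y)=\sum\zeta q(y)$. Thus
\begin{equation}\label{total}
\E(1,y)=-\tfrac14\langle p_1(E_y),[X]\rangle .
\end{equation}

\subsection{The curvature vector}
In the telescope \eqref{tel} of the complexes $C_j\otimes\mathfrak{so}(3)$, evaluate each matrix entry at $t=h$, the height of its row. Twist by $y$ and symmetrize $S$. If $h\geq j+2$ at a cell of level $j$, its components $c_j,b_j$ are coupled only to each other, so no smallness of curvature is needed there. We define $w=w(y)\in\T^2$ by
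\begin{align*}
b_j&=2^{(j-h)_+}\big((1-\beta_j)Ra_{j+1}+\beta_jm_j\big),\\
c_j&=2^{(j-1-h)_+}\big((1-\beta_{j-1})da_j+\beta_{j-1}F_j\big)&&\text{if }h<j,\\
c_j&=\alpha_jF_j-(1-\alpha_j)\lambda_jdm_j&&\text{if }h\geq j.
\end{align*}
Here and below, $(x)_+=\max\{x,0\}$. Thus $w$ consists of the curvature near level $h$, the mismatches at coarser levels, and the weighted coboundaries of the details at finer levels. It depends continuously on $y$ and $h$. An inequality holds \emph{locally} if its left side at a cell is bounded by the sum of its right side over boundedly many neighboring cells.

\begin{lemma}\label{basic}
Given $\eta>0$, the following hold for admissible $y$ if $\theta$ and $\eps$ are small.
\begin{enumerate}
\item[(i)] The twisted telescope is an $\eta$-Poincar\'e complex with a uniform bound.
\item[(ii)] Locally, $|w|\lesssim\rho$, $\ \rho\lesssim|w|+\eta\rho$, $\ |dw|\lesssim\eta\rho$, and $|q|\lesssim\rho^2$.
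\item[(iii)] If $\Omega=\Omega(h)>0$ and $|(\log\Omega)'|\leq1$, then $\langle S\Omega w,\Omega w\rangle=-\sum\Omega^2q+O(\eta)|\Omega\rho|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The identities \eqref{poinc} are affine in $(S',H)$. Using a partition of unity in $t$, we may take these operators Lipschitz in $t$, at the cost of a small error. Letting $t$ vary and twisting then add errors $O(\theta+\eps)$. This gives (i).

By \eqref{gauge}, $dF_j$ and $RF_{j+1}-F_j-dm_j$ are of second order. Substituting this into \eqref{tel} shows that $dw=0$ to first order when $h$ is constant. On the fine blocks, $w$ is a multiple of the coboundary of $a$, so there the error is $O(\eps)$ relative to $a$ itself. This proves the bound for $dw$.

For the lower bound let $j\leq h\leq j+1$. If $\beta_j=1$, then $w$ contains $m_j$ and $F_{j+1}$, which control $F_j$ and $a_{j+1}$. If $\beta_j<1$, then $w$ contains $F_j$. The differences $m_j-Ra_{j+1}$ and $F_{j+1}-da_{j+1}$ are $O(|F_j|+\eps|a_{j+1}|)$, so $w$ controls $Ra_{j+1}$ and $da_{j+1}$. It does so on all finer levels as well. Finally, $Ra$ and $da$ control $a$. Indeed, locally $a=d\xi+O(|da|+\eps|a|)$. Since $a$ vanishes on the edges $vv^*$, we have $\xi(v)=\xi(v^*)$ up to the same error, and $Ra$ bounds the differences of $\xi$ at adjacent coarse vertices. The other two bounds in (ii) are clear.

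Where $\varphi_{j-1}\neq\varphi_j$, the component $c_j$ of $w$ equals $F_j$. So (iii) follows from \eqref{quad}, Proposition~\ref{model}(iv), and the formula for $z_h$.
\end{proof}

\subsection{The height of a connection}
For a $2$-cell $\sigma$ put $r_\sigma=[2|F(\sigma)|/\eps-1]$, where $|F|$ is read off from the rotation angle. For an edge use the same formula with $m$. If $r_\sigma>0$ we call $\sigma$ a \emph{trigger}. Define $h_y$ by
\begin{equation}\label{height}
2^{-h_y(x)}=\min\Big\{2^{-j_0},\ \min_\sigma\Big(\frac{2^{-j(\sigma)}}{4r_\sigma}+\theta\dist(x,\sigma)\Big)\Big\},
\end{equation}
where $\sigma$ runs over the triggers and $j(\sigma)$ is the level. This depends continuously on $y$. If $r_\sigma=1$, then $h_y\geq j(\sigma)+2$ at $\sigma$. If the minimum at $x$ is attained by $\sigma$, then
\begin{equation}\label{binding}
\dist(x,\sigma)\leq2^{-h_y(x)}/\theta,\qquad h_y(x)\leq h_y(\sigma)\leq j(\sigma)+2 .
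\end{equation}

Suppose now that Theorem~\ref{main} fails for a class $e$. Let $L$ be the oriented plane bundle with Euler class $e$, and put $E=\R\oplus L$. Let $\mathcal Y$ be the open set of connections with all mismatches less than $2\eps$, with $\max h_y<D-1$, and with $E_y\cong E$. Each $y\in\mathcal Y$ is admissible for $h_y$, and from now on $h=h_y$. By \eqref{total}, the total charge is $\frac12$.

\section{Necks and a priori estimates}\label{necks}

The unmodified equation is $P_+(w(y)+\psi)=0$, with an auxiliary unknown $\psi\in\T^0\oplus\T^3$. In this section we modify it so that its solutions have bounded height.

\subsection{Chern--Simons values}
Fix an integer $k>j_0$ and write $u=h-k$. The \emph{band} at $k$ consists of the cells with $0<u<16$. We call it \emph{bounded} if it contains at most $2\n$ vertices of level $k$. The number $\n$ will be fixed in Proposition~\ref{energy}, and constants may depend on it unless we say otherwise. Put $\zeta_k=[(u-5)/2]$.

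For $0\leq\tau\leq1$, let $Z_\tau$ be the set of $2$-cells of level $k$ with $2+\tau\leq u\leq10+\tau$. Let $\Phi_\tau(y)$ list their holonomies minus the identity. Put $\z_\tau=\partial(1_{\{u\geq5+\tau\}}z_k)$, an integral $3$-cycle. For bounded bands, the pair $(Z_\tau,\z_\tau)$ has only finitely many combinatorial types.

Suppose that $y_k$ is close to a connection which is flat near $\z_\tau$. Let $\f_\tau(y)$ be minus the integral over $\z_\tau$ of the Chern--Simons form relating the two. The flat connections form a real algebraic set. Nearby ones are thus joined by short piecewise smooth paths of flat connections, along which the integral is constant. So $\f_\tau$ is well defined, analytic, and gauge invariant, and $|\nabla\f_\tau|\lesssim|\Phi_\tau|$.

On the band we have $z_h-z_k=\partial\sum_{j\geq k}\varphi_j\Gamma_j$. Hence $\partial(\zeta_kz_h)-\z_\tau=\partial\Xi_\tau$ for a bounded chain $\Xi_\tau$ supported in $4<u<8$. We define $c_k(y)$ by
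\begin{equation}\label{cs}
\E(\zeta_k,y)=c_k(y)+\f_\tau(y)-\langle p(y),\Xi_\tau\rangle .
\end{equation}
By Stokes' theorem, $c_k$ is constant under small admissible deformations. It equals $\E(\zeta_k,y)$ if $y$ is flat on $4\leq u\leq8$. In particular it is independent of $\tau$ and locally independent of $h$.

\begin{lemma}\label{levels}
Suppose that the bands at $k$ and $k+1$ are bounded, and that $\sum\rho^2$ over them is sufficiently small. Then $c_k(y)=c_{k+1}(y)$, and $\E(\zeta_k,y)-c_k(y)$ tends to zero with $\sum\rho^2$, uniformly in $k$. Suppose moreover that $y$ takes values in $\SO(2)$, that $\{h\geq k\}$ is covered by $\n$ balls of radius $2^{1-k}/\theta$, and that $k$ is large. Then $c_k(y)=0$.
\end{lemma}

\begin{proof}
By \eqref{control} and compactness, $y_k$ is close to a connection that is flat on $2\leq u\leq12$. Move it there, and shrink the details to zero with a cutoff. This small deformation ends at a connection which is flat on $3\leq u\leq11$. For it, $c_k$ and $c_{k+1}$ are the same sum. The second claim follows from \eqref{cs}.

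In the abelian case the deformation can be taken abelian. The curvature inside the flat region is then a closed real $2$-form, and $-c_k$ is a multiple of the square of its class. This class is supported in a set with small components, which are null-homotopic in $X$. So it vanishes.
\end{proof}

The next lemma uses that $X$ is a manifold near every point. Its constants are not uniform in $k$.

\begin{lemma}\label{trivial}
For every $k$ and $\eps'>0$ there are $k''>k+20$ and $\delta>0$ such that the following holds when $D$ is large. Suppose that $\{h\geq k''\}$ is covered by $\n$ balls of radius $2^{1-k''}/\theta$ centered in it, and that $\sum\rho^2\leq\delta$ over $k+15\leq h\leq k''+10$. Then $\E(\zeta_{k''},y)$ is within $\eps'$ of an integer.
\end{lemma}

\begin{proof}
By compactness of $X$ we can choose radii $2^{-k-20}=r_0\gg r_1\gg\dots\gg r_{\n^2+1}$ with the following property. Each $B(x,r_l)\setminus B(x,r_{l+1})$ contains an open set homeomorphic to $S^3\times\R$, taken from a finite list, which in turn contains the closure of a metric annulus $\{r/4<\dist(x,\cdot)<4r\}$ with $r_{l+1}\ll r\ll r_l$. Take $k''$ with $2^{-k''}/\theta\ll r_{\n^2+1}$. For some $l$, no two centers of the given balls have distance in $(r_{l+1}/10,10r_l)$; here we use every third radius, after lengthening the list if necessary. So the balls fall into clusters, which are surrounded by disjoint annuli as above. On these annuli $k+16<h<k''$.

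Fix a level which is fine enough for all sets in the finite list. At this level, every simple edge loop in one of the metric annuli bounds a disc made of boundedly many $2$-cells in the surrounding copy of $S^3\times\R$. By \eqref{control}, $y$ is therefore within $C(k)\sqrt\delta$ of a trivial connection on the metric annulus, at all levels from $h$ on. Make it trivial there, and extend it trivially to the outside. The resulting bundle is trivial outside a small ball. So its class $w_2$ vanishes, and by \eqref{total} its charge is an integer. The sum of these integers differs from $\E(\zeta_{k''},y)$ by at most $C(k)\delta$.
\end{proof}

\subsection{Contracting the curvature}
Consider a bounded band. Put
$$n_k(y)^2=\sum[u-1][10-u]\,|F_k|^2+\sum_{j>k}\sum[u-1][14-u]\,4^{j-k}|a_j|^2 .$$
Let $\eps_1$ be small, and suppose $n_k(y)\leq2\eps_1$ and $0<t\leq2\eps_1$. For $0<s\leq1$ we define a connection $y^s$. Let $V_\tau$ be the field of Lemma~\ref{radial} for $\Phi_\tau$ and $\f_\tau$; it moves only the edges of the cells in $Z_\tau$. The constants $K_1$ and $K$ will be fixed below. Starting from $y_k$ and $\vartheta=1$, solve for $0\leq\tau\leq1$
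$$\frac{dy_k}{d\tau}=\log(1/s)\,\varpi\,V_\tau(y_k,\vartheta t),\qquad\frac{d\vartheta}{d\tau}=-\log(1/s)\,\varpi\,\vartheta,\qquad\varpi=\Big[2-\frac{2|\Phi_\tau|}{K_1\vartheta t}\Big].$$
The endpoint is $y^s_k$. At levels above $k$, multiply the details by $s^{[u-2][13-u]}$. Keep the other coordinates of Section~\ref{connections} fixed.

The field $V_\tau$ changes at finitely many times, which depend continuously on $h$. So $y^s$ depends continuously on $(y,s,t)$; this is the reason for letting $Z_\tau$ slide. We have $y^1=y$. At levels at least $k$, the connection $y^s$ is within $O(\eps_1^\gamma)$ of $y$, and it equals $y$ where $u\geq14$. In particular it is admissible for $h$. Below, $o(1)$ denotes a quantity that tends to zero with $\eps_1$.

\begin{lemma}\label{contract}
Suppose that $n_k(y)\leq t$, that $\sum\rho(y^s)^2\lesssim s^2t^2$ over $8\leq u\leq16$, and that the mismatches of levels below $k$ vanish where $u\geq1$. Then the following hold.
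\begin{enumerate}
\item[(i)] There is no trigger of level at least $k$ with $4\leq u\leq15$.
\item[(ii)] On $3\leq u\leq10$ we have $F_k(y^s)=sF_k(y)+o(st)$. On $4\leq u\leq8$ the same holds, in the $\ell^2$-norm, for $w$ and $\rho$, and $p(y^s)=s^2p(y)+o(s^2t^2)$.
\item[(iii)] Given a number $r=O(t^2)$, put $g(s)=\E(\zeta_k,y^s)-c_k(y)+s^2r$. Then $g(s)\lesssim\sqrt s$. If $g(s)>0$, then $g(s)\leq g(1)+o(t^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
While a cell belongs to $Z_\tau$, its holonomy minus the identity, divided by $\vartheta$, changes in total by $O(t^{1+\gamma})$. A cell with $u\leq9$ belongs to $Z_\tau$ from the start until it leaves, and initially this quotient is $O(t)$. A cell with $u>9$ belongs to $Z_\tau$ from its entry to the end. At the end the quotient is $O(t)$, by \eqref{control} for $y^s$ and because $\vartheta\geq s$. Hence $|\Phi_\tau|\leq C\vartheta t$ throughout, with $C$ independent of $K_1$. We take $K_1=2C$. Then $\varpi=1$ and $\vartheta=s^\tau$, which proves the first claim in (ii).

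In a local tree gauge, each edge of level $k$ is a product of boundedly many conjugates of $2$-cell holonomies. So the forms $b$ of \eqref{gauge} for $y^s_k$ and $y_k$ agree up to the factor $s$ and an error $o(st)$, and the two gauges differ by $o(1)$. The details are multiplied by exactly $s$. This gives the rest of (ii). Claim (i) follows from \eqref{control}, since $y^s$ is within $o(1)$ of $y$ and has size $o(1)$ on this part of the band.

For (iii), the difference $\f_\tau-\f_0$ is the value of $p$ on a bounded chain of level $k$. It is thus at most $C\vartheta^2t^2$, and its derivative along $V_\tau$ is $-2(\f_\tau-\f_0)+O((\vartheta t)^{2+\gamma})$. If $K\geq4C$, it follows that
$$V_\tau\f_0=-\mu'\f_0+O((\vartheta t)^{2+\gamma}),$$
where $\mu'\in[\frac12,2]$, and $\mu'=2$ if $|\f_0|\leq\frac34K\vartheta^2t^2$. Integrating, we get $\f_0(y^s)=\Theta(\f_0(y)+o(t^2))$ with $s^2\leq\Theta\leq\sqrt s$. Moreover $\Theta=s^2$ if $|\f_0(y)|\leq Kt^2/2$. By \eqref{cs} and (ii),
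$$g(1)=\f_0(y)+r',\qquad g(s)=\Theta\f_0(y)+s^2r'+o(\Theta t^2),\qquad|r'|\leq C't^2,$$
with $C'$ independent of $K$. We take $K\geq8C'$. The first claim is now clear.

If $|\f_0(y)|\leq Kt^2/2$, then $g(s)=s^2(g(1)+o(t^2))$, and the second claim follows. If $\f_0(y)<-Kt^2/2$, then $g(s)<0$. If $\f_0(y)>Kt^2/2$, then
$$g(1)-g(s)\geq(1-\sqrt s)Kt^2/2-(1-s^2)C't^2-o(t^2)\geq-o(t^2).\qedhere$$
\end{proof}

\subsection{The equation}
We contract at $J$ heights $k_1<\dots<k_J$. At each of them there are two new unknowns, $\xi_i\in\R$ and $t_i>\sqrt{\eta_0}/2$, and two small constants $\delta_i$ and $s_i^*$. Choose a continuous gauge invariant function $A_i(y,t_i)\in[0,1]$ as follows. It vanishes unless the band at $k_i$ is bounded, $n_{k_i}(y)<2\eps_1$, $t_i<2\eps_1$, and $\max h>k_i$. It equals $1$ if the bands at $k_i-1$, $k_i$ and $k_i+1$ together have at most $\n$ vertices of level $k_i$, $n_{k_i}(y)\leq\eps_1$, $t_i\leq\eps_1$, and $\max h\geq k_i+1$. Put
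$$s_i=(s_i^*)^{A_i[\xi_i]},\qquad\Pi_i=s_1^2\cdots s_i^2,\qquad\Pi_0=1.$$
Let $y^{(i)}$ be the contraction of $y$ at $k_i$ with parameters $s_i$ and $t_i$, and let $y^{(0)}=y$. Write $\zeta_i$ for $\zeta_{k_i}$, with $\zeta_0=1$ and $\zeta_{J+1}=0$. We undo the contractions by rescaling, and set
$$\tilde w=\sum_{l=0}^J(\zeta_l-\zeta_{l+1})\frac{w(y^{(l)})}{\sqrt{\Pi_l}},\qquad\tilde\rho^2=\sum_{l=0}^J(\zeta_l-\zeta_{l+1})\frac{\rho(y^{(l)})^2}{\Pi_l},$$
$$q_l=(\zeta_l-\zeta_{l+1})\frac{q(y^{(l)})}{\Pi_l},\qquad\tilde q=\sum_{l=0}^Jq_l .$$
Let $\chi_i=(1+e^{k_i+6-h})^{-1}$, with $\chi_0=1$ and $\chi_{J+1}=0$. Note that $\chi_i-\chi_l$ is a constant multiple of $\chi_i(1-\chi_l)$. Define
\begin{align*}
G_i&=\Pi_{i-1}\Big(\sum_{l<i}\sum\chi_iq_l-\sum_{l\geq i}\sum(1-\chi_i)q_l\Big),\\
g_i&=\E(\zeta_i,y^{(i)})-c_{k_i}(y)+s_i^2(G_i+\eta_0)\qquad\text{where }A_i>0.
\end{align*}
Our equations are
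\begin{gather}
P_+(\tilde w+\psi)=0,\label{eq1}\\
t_i=\Big(\eta_0+n_{k_i}(y)^2+\Pi_{i-1}\sum\chi_i(1-\chi_i)\tilde\rho^2\Big)^{1/2},\label{eq2}\\
\xi_i=[\xi_i+A_ig_i-\delta_i].\label{eq3}
\end{gather}
The projection $P_+$ is formed with $y$ and $h_y$. All terms are continuous and gauge equivariant.

The constants are chosen in the following order: $\eta$; then $\theta$ and $\eps$; then $\n$; then $\eps_1$; then $J$ large; then $\eta_0$ with $J\eta_0\ll\eps_1^2\ll\eps^2$; then $k_1$ large. Given $k_i$, we take $k_i''$ from Lemma~\ref{trivial}, with $\eps'$ a small multiple of $\eps^2$. We take $\delta_i$ much smaller than the $\delta$ of that lemma, and $s_i^*\ll\delta_i^2$. Put
$$L_i=100+\log\big(J/(\eta_0\delta_i(s_1^*\cdots s_i^*)^2)\big).$$
We choose $k_{i+1}$ so large that there are very many integers between $k_i''+L_i$ and $k_{i+1}-L_i$; we call them \emph{free heights}. The integers between $j_0+20$ and $k_1-\log(J/\eta_0)-100$ are also called free. The construction ends with $k_{J+1}$, at which there is no contraction. Finally $D$ is taken large.

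\subsection{Estimates for solutions}
Consider a solution of \eqref{eq1}--\eqref{eq3}. On a cell of level $j\leq h-2$, equation \eqref{eq1} says that the corresponding entry of $\tilde w$ vanishes. Together with \eqref{eq2}, this shows that Lemma~\ref{contract}(i) and (ii) apply whenever $A_i>0$. By (ii), the two terms of $\tilde w$, $\tilde\rho$ and $\tilde q$ nearly agree where $0<\zeta_i<1$. In view of the spacing of the $k_i$, it follows that $G_i=O(t_i^2)$. So (iii) applies as well, with $r=G_i+\eta_0$.

If $s_i<1$, then $\xi_i>0$, and \eqref{eq3} gives $g_i\geq\delta_i>0$. By (iii),
\begin{equation}\label{flux}
\Delta_i:=\E(\zeta_i,y^{(i)})-\E(\zeta_i,y)-(1-s_i^2)G_i\leq\eta_0+o(t_i^2).
\end{equation}
If $s_i=1$, then $\Delta_i=0$. If $A_i=1$, then $\xi_i=1$ is impossible, because it would give $g_i\lesssim\sqrt{s_i^*}\ll\delta_i$. Thus
\begin{equation}\label{full}
A_i=1\quad\text{implies}\quad g_i\leq\delta_i .
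\end{equation}
The term $n_{k_i}(y)$ is controlled by $\rho(y)$ for $u\leq8$, and by $\rho(y^{(i)})/s_i$ for $u\geq7$, up to $o(t_i)$. Hence
\begin{equation}\label{tsize}
t_i^2\lesssim\eta_0+\Pi_{i-1}\sum\chi_i(1-\chi_i)\tilde\rho^2 .
\end{equation}

\begin{lemma}\label{weighted}
Let $\Omega=\Omega(h)>0$ with $|(\log\Omega)'|\leq1$. Then, with $c>0$ independent of $\n$,
$$c\big(|\Omega\tilde\rho|^2+|\Omega\psi|^2\big)\leq\sum\Omega^2\tilde q+\sum_{i:\,s_i<1}\frac{\Omega(k_i)^2}{\Pi_{i-1}}\,o(t_i^2).$$
\end{lemma}

\begin{proof}
Put $v=\tilde w+\psi$. We have $\Omega B\Omega^{-1}=B+O(\theta)$. By Lemmas~\ref{gap} and \ref{basic}(i) and the Riesz formula for spectral projections, $\Omega P_+\Omega^{-1}=P_++O(\theta)$. So \eqref{eq1} gives $|P_+\Omega v|\lesssim\theta|\Omega v|$, and therefore $\langle B\Omega v,\Omega v\rangle\leq-c|\Omega v|^2$. For reasons of degree,
$$\langle B\Omega v,\Omega v\rangle=\langle S\Omega\tilde w,\Omega\tilde w\rangle+2\langle d\Omega\tilde w,\Omega\psi\rangle .$$
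By Lemma~\ref{contract}(ii), the estimates of Lemma~\ref{basic}(ii) and (iii) hold for $\tilde w,\tilde\rho,\tilde q$. The only additional errors occur near the heights $k_i$, and they have norm $o(t_i)/\sqrt{\Pi_{i-1}}$. Inserting these estimates and absorbing the terms with a factor $\eta$ proves the lemma.
\end{proof}

\begin{proposition}\label{energy}
Put $\omega^2=\sum_{i=0}^J\Pi_i(\chi_i-\chi_{i+1})$. Every solution satisfies
$$|\omega\tilde\rho|^2+|\omega\psi|^2+\sum t_i^2\lesssim1 .$$
There is $\n$, depending only on $X$, $\theta$ and $\eps$, such that for every $k>j_0$ the set $\{h\geq k\}$ is covered by $\n$ balls of radius $2^{1-k}/\theta$ centered in it, and contains at most $\n$ vertices of level $k+1$.
\end{proposition}

\begin{proof}
We have $\omega^2=1-\sum_i(\Pi_{i-1}-\Pi_i)\chi_i$. Comparing this with $\Pi_l=1-\sum_{i\leq l}(\Pi_{i-1}-\Pi_i)$ gives
\begin{equation}\label{identity}
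\sum\omega^2\tilde q=\sum_l\E(\zeta_l-\zeta_{l+1},y^{(l)})-\sum_i(1-s_i^2)G_i=\tfrac12+\sum_i\Delta_i .
\end{equation}
By the spacing, $\omega(k_i)^2\lesssim\Pi_{i-1}$. By \eqref{tsize}, $\sum t_i^2\lesssim J\eta_0+|\omega\tilde\rho|^2$. The first claim now follows from Lemma~\ref{weighted} and \eqref{flux}. The bound for $|\omega\tilde\rho|$ is independent of $\n$, because all constants that depend on $\n$ multiply terms $o(t_i^2)$.

If $h(x)\geq k$, take a trigger $\sigma$ as in \eqref{binding}. By Lemma~\ref{contract}(i), it does not lie where a contraction is in effect. So \eqref{control} gives $\sum\omega^2\tilde\rho^2\gtrsim\eps^2$ within distance $O(2^{-k})$ of $\sigma$. A $2^{-k}/\theta$-separated family of such triggers thus has $O(\eps^{-2})$ members. This and the doubling property give the second claim.
\end{proof}

Let $k'$ be a free height, and let $i$ be the number of $k_l$ below it. Put
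$$\chi'=(1+e^{k'+6-h})^{-1},\qquad e'=\Pi_i\sum\chi'(1-\chi')\tilde\rho^2 .$$

\begin{lemma}\label{inner}
If $\max h\geq k'+20$, then
$$c\eps^2-O(e'+J\eta_0)\leq\E(\zeta_{k'},y)\leq\tfrac12+O(e'+J\eta_0).$$
\end{lemma}

\begin{proof}
Split $\omega^2=\Omega_{\rm in}^2+\Omega_{\rm out}^2$, where
$$\Omega_{\rm in}^2=\Pi_i(\chi'-\chi_{i+1})+\sum_{l>i}\Pi_l(\chi_l-\chi_{l+1}).$$
Both weights satisfy the hypothesis of Lemma~\ref{weighted}. As in \eqref{identity},
$$\sum\Omega_{\rm in}^2\tilde q=\E(\zeta_{k'},y)+\sum_{l>i}\Delta_l+O(e'+\eta_0),$$
$$\sum\Omega_{\rm out}^2\tilde q=\tfrac12-\E(\zeta_{k'},y)+\sum_{l\leq i}\Delta_l+O(e'+\eta_0).$$
For each weight, the errors $o(t_l^2)$ from its own side of $k'$ are absorbed using \eqref{tsize}. Those from the other side are $O(\eta_0)$ by the spacing. Finally, a trigger of height at least $k'+20$ gives $|\Omega_{\rm in}\tilde\rho|^2\gtrsim\eps^2$.
\end{proof}

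\begin{proposition}\label{depth}
Every solution has $\max h<k_{J+1}$. If $y$ takes values in $\SO(2)$, then $\max h<k_1$.
\end{proposition}

\begin{proof}
The sum of the numbers $e'$ over all free heights is $O(1)$. So in each range of free heights there is one with $e'$ as small as we wish. Suppose that $y$ is abelian and $\max h\geq k_1$. Take such a height $k'<k_1$, large enough for the last part of Lemma~\ref{levels}. That lemma shows that $\E(\zeta_{k'},y)$ is close to $0$, contradicting Lemma~\ref{inner}.

Now let $y$ be arbitrary, and suppose that $\max h\geq k_{J+1}$. By Proposition~\ref{energy} there is $i\in\{1,\dots,J\}$ with
$$t_i^2+\Pi_i\sum(\chi_i-\chi_{i+1})\tilde\rho^2\lesssim1/J .$$
Since $J$ is large, $A_i=1$, and $g_i\leq\delta_i$ by \eqref{full}. Choose a free height $k'$ between $k_i$ and $k_{i+1}$ with $e'\ll\delta_i$. The connection $y^{(i)}$ has small size on all the bands from $k_i$ to $k'$. By Lemma~\ref{levels}, its Chern--Simons values on these bands all equal $c_{k_i}(y)$. If $e'$ is small enough, the same lemma gives $|\E(\zeta_{k'},y)-c_{k_i}(y)|\leq\delta_i$.

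Apply Lemma~\ref{weighted} with $\Omega^2=\Pi_i(\chi_i-\chi')$. By the definitions of $G_i$ and $g_i$,
$$\sum\Omega^2\tilde q=g_i-s_i^2\eta_0+c_{k_i}(y)-\E(\zeta_{k'},y)+O(\delta_i)\leq O(\delta_i)-s_i^2\eta_0 .$$
The error from $k_i$ is $s_i^2o(t_i^2)$, which by \eqref{tsize} is $o(s_i^2\eta_0+|\Omega\tilde\rho|^2)$. By the spacing, the errors from the earlier heights add up to at most $s_i^2\eta_0/2$, and those from the later heights to at most $\delta_i$. Therefore $|\Omega\tilde\rho|^2\lesssim\delta_i$. In particular,
$$\sum\rho(y)^2\lesssim\delta_i\qquad\text{over }k_i+15\leq h\leq k'+10 .$$
By Lemma~\ref{trivial}, $\E(\zeta_{k'},y)$ is within $\eps'+O(\delta_i)$ of an integer. This contradicts Lemma~\ref{inner}.
\end{proof}

\begin{corollary}\label{compact}
The set of solutions is compact.
\end{corollary}

\begin{proof}
The unknowns $\psi$, $t_i$, $\xi_i$ are bounded, $t_i\geq\sqrt{\eta_0}$, and $\max h<k_{J+1}<D-2$. It remains to bound the mismatches. An edge of level $j$ with mismatch at least $\eps$ has height at least $j+2$, so its entry in $\tilde w$ vanishes. By Lemma~\ref{contract}(i), this entry is a positive multiple of the mismatch of $y$, which is absurd. So the solutions stay away from the boundary of $\mathcal Y$.
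\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proof}

Equations \eqref{eq1}--\eqref{eq3} define a continuous equivariant section of a vector bundle over a finite-dimensional manifold, on which the compact gauge group acts. Its zero set is compact. We determine the points with non-trivial stabilizer, count the zeros among them, and derive a contradiction.

\subsection{Reducible connections}
Suppose that a non-trivial gauge transformation fixes $y\in\mathcal Y$. Its axis is a line field on $V_D$ which is parallel for $y_D$. The $2$-complex of level $D$ is simply connected and its holonomies are small, so the line field has a parallel unit section. This section is parallel at all levels, because the mismatches are small. There cannot be a second axis, since $E$ is non-trivial. So the stabilizer is $\SO(2)$, and $E\cong\R\oplus L'$.

The Euler class $e'$ of $L'$ satisfies $e'\equiv e\pmod2$ and $e'^2=-2$. If $e'\neq\pm e$, then $(e+e')/2$ and $(e-e')/2$ are non-zero integral classes whose squares add up to $-2$. Both then have square $-1$, and their sum is $e$, contrary to our assumption. Hence $e'=\pm e$, and reversing the section exchanges the two signs. Modulo gauge, the points with non-trivial stabilizer are therefore given by the $\SO(2)$-connections of class $e$, with $\psi$ along the axis.

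Since $\dim\T^1-\dim\T^0$ is the number of edges of all levels minus the number of vertices of level $D$, we can compare unknowns and equations. Per dimension of the coefficients, the number of unknowns, minus the dimension of the gauge group, minus the number of equations, is the index of the telescope. At a reducible connection, $\mathfrak{so}(3)$ splits into the axis and a complex line of weight one. To compute the two indices, deform $h$ linearly in $2^{-h}$ to the constant $D$. Then deform the curvature $F_D$ linearly to that of a fixed continuous transport on $L$. By Lemma~\ref{telescope} and Theorem~\ref{index}, the real part has index $-1$, and the complex part has complex index
$$-1-e^2=1 .$$
Taking the stabilizer into account, the reducible problem has as many equations as unknowns, and the moduli space of irreducible solutions has expected dimension one.

\subsection{Counting the reducible solutions}
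By Proposition~\ref{depth}, all $A_i$ vanish near the reducible solutions. There \eqref{eq2} and \eqref{eq3} simply determine $t_i$ and $\xi_i$, and \eqref{eq1} is the unmodified equation.

An admissible $\SO(2)$-connection of class $e$ is determined up to gauge by the real cocycle $F_D$, which represents a fixed multiple of $e$, and by the real cochains $m_j$. These data range over an affine space $\mathbb A$. For fixed $h$, the quantities $F_j$, $a_j$ and $w$ extend to affine functions on all of $\mathbb A$, and no twisting occurs on the axis. We extend $h_y$ to $\mathbb A$ by using the real values of $F$ and $m$ in \eqref{height} and truncating at $D-1$. On $\mathcal Y$ this is the same function as before. Indeed, a cell whose real curvature exceeds its rotation angle has a much finer trigger with $r_\sigma=1$ nearby, so it never attains the minimum.

On $\mathbb A$, replace $p$ by the quadratic cocycle in \eqref{quad}, extended to mixed simplices by the same Whitney product. Then \eqref{total} and Lemmas~\ref{basic} and \ref{weighted} hold, without contractions, for every height function and with no smallness assumption. This has two consequences.

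First, for fixed $h$ the linear part of $(y,\psi)\mapsto P_+(w+\psi)$ is injective, since a zero of it has total charge $0$. The dimensions agree, so it is an isomorphism. Moreover, the zeros are bounded uniformly in $h$. Deforming $h_y$ to a constant, we conclude that the extended equation has degree $\pm1$.

Second, the proofs of Proposition~\ref{energy}, Lemma~\ref{inner}, and the abelian part of Proposition~\ref{depth} apply to the extended equation. So all its zeros have $\max h<k_1$, and they are genuine reducible solutions. Hence the reducible solutions have odd total degree.

\subsection{Conclusion}
Approximate the bundle and the section by smooth equivariant ones, keeping the zero set compact. Perturb the section so that its restriction to the reducible locus is transverse to zero. It then has an odd number of zeros there. At each of them, the derivative in the normal directions is a complex linear map of index one, and a further equivariant perturbation makes it surjective. Near such a zero, the solutions modulo gauge form a copy of $\mathbb C/S^1=[0,\infty)$.

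On the complement of the reducible locus the gauge group acts freely, and we perturb the section to be transverse there too. The solutions modulo gauge now form a compact one-dimensional manifold with an odd number of boundary points. This is impossible, and the proof is complete. \qed

\end{document}
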